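# Radial complex scaling and Rellich's uniqueness theorem for anisotropic waves in conical media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider time-harmonic elastic and electromagnetic waves in media which are dilation invariant outside a ball, such as half-spaces, wedges, cones, and junctions of sectors filled with different anisotropic materials. We prove Rellich's uniqueness theorem, in its sharp form, for all such media. The coefficients are only bounded and measurable, and nothing is assumed about slowness surfaces or about surface, interface and edge waves. The proof uses an idea from the analysis of radial perfectly matched layers: a complex scaling preserves the ellipticity of an anisotropic operator as long as its radial and tangential stretchings are nearly equal. We also obtain a radiation condition, the limiting absorption principle, and an exponential resolvent bound for anisotropic solids with analytic cavities.

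## 1. Introduction

In 1943 Rellich [18] showed that a solution of the Helmholtz equation outside a ball vanishes if its mass in the shell $r<|x|<2r$ is $o(r)$. Much of scattering theory rests on this fact. It excludes trapped modes, and it gives the uniqueness of outgoing solutions, hence the limiting absorption principle at every frequency. The classical proofs use separation of variables, weighted energy inequalities for scalar operators [15], or the Fourier transform. The last method covers constant coefficients in the whole space [13] and in a half-space [19].

Many basic configurations of diffraction theory allow none of these methods. Examples are elastic wedges, polyhedral corners, and several crystals meeting along an edge. They are *conical*, that is, invariant under dilations. Scalar isotropic transmission problems of this kind were treated by Eidus [9]. For isotropic elasticity there are results on the locally perturbed half-space [8, 21] and on unperturbed planar wedges [7, 14]. For anisotropic elasticity, Sommerfeld-type conditions are available in exterior domains under geometric hypotheses on the slowness surface [17].

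More recent Rellich theorems concern the scalar Helmholtz equation. They cover homogeneous cones larger than a half-space [5], planar junctions of stratified media with sufficiently large angles [2], and the impedance half-space [25]. We know of no such theorem for a general anisotropic elastic wedge or cone, for Maxwell's equations at a junction of dielectric cones, or even for a scalar equation in three planar sectors with arbitrary anisotropic materials.

This leads to three questions.

- **Q1.** Does Rellich's theorem hold in every conical medium?
- **Q2.** Is there a radiation condition, independent of the types of waves which the medium carries, for which scattering by local perturbations is well-posed?
- **Q3.** Can the uniqueness be quantified at high frequencies?

**Answers to Questions 1 and 2.** Rellich's theorem holds in every conical medium (Theorem 3.1). As radiation condition we use analyticity and polynomial growth in the complexified radius, a version of the pole condition of [12]. Scattering by a local perturbation is then well-posed unless there is a compactly supported eigenfunction. For piecewise homogeneous media this exception never occurs (Theorem 4.2).

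**An answer to Question 3.** In every conical medium we estimate the near field by the radiated power, with explicit dependence on the frequency (Theorem 3.2). We deduce Burq's exponential resolvent bound [6] for an anisotropic solid filling the whole space or a half-space, with analytic cavities (Theorem 4.3). For isotropic exterior domains see [4].

The main idea comes from the work of Halla, Kachanovska and Wess [11] on radial perfectly matched layers, which builds on [10]. For the scalar anisotropic wave equation they show that ellipticity is governed by the ratio of the radial to the tangential stretching, and they stabilize the layer by keeping this ratio near one. They also show that the scaled fundamental solution stays analytic if the source is far enough from the layer. We use the first principle to prove the second for all conical systems, where no explicit fundamental solution is available.

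Several other ingredients have a history. Balslev [3] and Simon [20] excluded positive eigenvalues of Schrödinger operators by combining complex scaling with Carlson's theorem. Slowly turning contours were used for the Laplacian in [22], and Proposition 3.4 is related to the analyticity results for cylinders in [1]. Section 3.3 follows Vainberg's passage from the propagator to the resolvent [23], and Section 4.1 uses Eidus's compactness argument. Our proof needs exact dilation invariance near infinity, so it does not cover the layers of finite thickness in [2] or the impedance condition in [25].

Section 2 introduces the model and explains the method. Section 3 treats conical media, and Section 4 their local perturbations. Two standard energy estimates are proven in Appendix A.

## 2. Problem setting and motivation

### 2.1. Problem setting

#### 2.1.1. The model

Let $d\ge2$ and $B_r=\{x\in\mathbb R^d:|x|<r\}$. We treat two first-order operators at once:

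- **(G)** $D=\nabla$, acting on $\mathbb C^m$-valued fields;
- **(M)** $D=\operatorname{curl}$, with $d=m=3$.

A *medium* consists of a nonempty open set $\Omega\subset\mathbb R^d$, a closed set $\Sigma\subset\partial\Omega$, and bounded measurable Hermitian matrix fields $\mathbf A,\rho$ on $\Omega$, with $\rho$ uniformly positive definite. We set
$$a(u,v)=\int_\Omega \mathbf A Du\cdot\overline{Dv},\qquad \langle u,v\rangle=\int_\Omega\rho u\cdot\overline v .$$

Let $\|u\|_S$ be the norm of $L^2(\Omega\cap S)$, and let $\|u\|_{1,S}^2=\|u\|_S^2+\|Du\|_S^2$. We omit $S$ if $S=\mathbb R^d$. For open $S$, the fields on $\Omega\cap S$ with $\|u\|_{1,S}<\infty$ form a Hilbert space $\mathcal X(S)$. Let $\mathcal V$ be the closure in $\mathcal X(\mathbb R^d)$ of the fields which vanish near $\Sigma$. Thus the boundary condition is essential on $\Sigma$ and natural elsewhere. All media satisfy the following assumption.

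**Assumption 2.1.** There is $c>0$ such that $a(u,u)\ge0$ and $a(u,u)+\langle u,u\rangle\ge c\|u\|_1^2$ for all $u\in\mathcal V$.

This holds if $\mathbf A$ is uniformly positive definite, as in acoustics and electromagnetism. For anisotropic elasticity it is Korn's second inequality. That inequality holds if $\Omega$ is, up to a null set, a finite union of uniformly Lipschitz domains, so cracks are allowed.

Let $H\ge0$ be the self-adjoint operator defined by $a$ and $\langle\cdot,\cdot\rangle$, and put
$$L=H^{1/2},\qquad G(k)=(H-k^2)^{-1}\quad(\operatorname{Im}k>0).$$
Then $G(k)^*=G(-\bar k)$.

A *source* is an element $f$ of the antidual $\mathcal X'(S)$ for some bounded open $S$. Its norm is $\|f\|_{-1}$, and its action is written $\langle f,v\rangle=\overline{\langle v,f\rangle}$. Fields in $L^2$ with bounded support are sources. We say that $u$ *solves $(H-k^2)u=f$ in* an open set $O\subset\mathbb R^d$ if $\psi u\in\mathcal V$ for all $\psi\in C_c^\infty(O)$, and
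$$a(u,v)-k^2\langle u,v\rangle=\langle f,v\rangle$$
for all $v\in\mathcal V$ with compact support in $O$. This includes the boundary and transmission conditions inside $O$.

#### 2.1.2. Conical media and outgoing solutions

**Definition 2.2.** A medium is *conical* if $\Omega,\Sigma,\mathbf A,\rho$ are invariant under $x\mapsto\zeta x$ for all $\zeta>0$.

In a conical medium the operators $U_\zeta u=\zeta^{d/2}u(\zeta\,\cdot)$ are unitary, preserve $\mathcal V$, and multiply $a$ by $\zeta^2$. Therefore
$$a(u,u)\ge c\|Du\|^2,\qquad U_\zeta LU_\zeta^{-1}=L/\zeta,\qquad G(k)U_\zeta=\zeta^{-2}U_\zeta G(k/\zeta).\tag{2.1}$$
The first relation follows by applying Assumption 2.1 to $U_\zeta u$ and letting $\zeta\to\infty$.

Let $Q=\{1<|x|<2\}$, and write $u[z]=u(z\,\cdot)|_Q\in\mathcal X(Q)$ for large $z>0$.

**Definition 2.3.** A field $u$ is *outgoing* if, for some $z_0>0$, the map $z\mapsto u[z]$ has a continuous extension to $\{\operatorname{Re}z>z_0,\ \operatorname{Im}z\ge0\}$ which is holomorphic in the interior and polynomially bounded for $\operatorname{Im}z\ge1$.

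Throughout, $\omega>0$ is the frequency, and $c,C>0$ depend only on the medium. Constants $C_\omega$ may also depend on $\omega$, but satisfy $C_\omega\le e^{C\omega}$ for $\omega\ge1$.

### 2.2. Large scaling angles: the obstruction and a way around it

Outgoing waves should decay exponentially as $\operatorname{Im}z\to+\infty$, and incoming waves as $\operatorname{Im}z\to-\infty$. A wave which radiates no power is of both kinds. A bounded holomorphic function in a right half-plane which decays exponentially in both vertical directions is zero. To use this we need the whole half-plane, hence scaling angles up to $\pi/2$.

Anisotropy obstructs such angles. A scaling $r\mapsto r_\sigma(r)$ stretches the radial direction by $d_\sigma=r_\sigma'$ and the tangential directions by $\tilde d_\sigma=r_\sigma/r$. By [11, Sections 3 and 4], the scaled operator loses ellipticity once $|\arg(d_\sigma/\tilde d_\sigma)|$ reaches a threshold. This threshold tends to zero as the anisotropy grows, and the frequency shift of [11] keeps the ratio below it.

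The criterion, however, involves only the ratio. For $r_\sigma=e^{t\phi(r)}r$ we have
$$\tilde d_\sigma=e^{t\phi},\qquad d_\sigma/\tilde d_\sigma=1+t\,r\phi'(r).$$
If $\phi$ varies slowly in $\log r$, the ratio stays near one while the angle becomes large. The price is a layer whose outer and inner radii differ by a large fixed factor. This factor will play the role of the separation constant $\mu_*$ of [11].

## 3. Uniqueness and limiting absorption in conical media

In this section the medium is conical. We prove the following two results.

**Theorem 3.1 (Rellich's theorem).** *Let $u$ solve $(H-\omega^2)u=0$ in $\{|x|>R\}$. If*
$$\liminf_{r\to\infty}\ \frac1r\int_{\Omega\cap\{r<|x|<2r\}}|u|^2=0,\tag{3.1}$$
*then $u=0$ for $|x|>R$.*

Condition (3.1) is sharp already for the Helmholtz equation. Nothing is required of $u$ on $|x|=R$.

**Theorem 3.2.** *Let $f\in\mathcal X'(B_1)$.*

1. *The limits $G(\pm\omega)f=\lim_{k\to\pm\omega}G(k)f$ exist in $\mathcal X(B_r)$ for every $r$. The field $u=G(\omega)f$ is the only outgoing solution of $(H-\omega^2)u=f$ in $\mathbb R^d$.*
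2. *The radiated power $E(f):=\operatorname{Im}\langle u,f\rangle$ is nonnegative. There is $z_1>0$, depending only on the medium, such that for all $1\le\xi\le N$,*
$$\|u[z_1+\xi]\|_{1,Q}\le C_\omega\,\xi\,(\xi/N)^{c\omega\xi}\Big(\|f\|_{-1}+e^{C\omega N}E(f)^{1/2}\Big).\tag{3.2}$$
*In particular, if $E(f)=0$, then $u=0$ for $|x|>z_1+1$.*

Theorem 3.2 is proven in Section 3.5, and Theorem 3.1 in Section 3.6.

### 3.1. An auxiliary static problem

We remove the frequency by adding a variable. Write $X=(x,\tau)\in\mathbb R^n$ with $n=d+1$, and let a prime denote $\partial_\tau$.

Let $O\subset\mathbb R^d$ be open and $I$ an open interval. We call $W$ a *static solution* in $O\times I$ if $\psi W\in C^\infty(I;\mathcal V)$ for all $\psi\in C_c^\infty(O)$, and
$$a(W(\tau),v)=\langle W''(\tau),v\rangle$$
for all $v\in\mathcal V$ with compact support in $O$. In case (M) we also require $\langle W'(\tau),v\rangle=0$ for those $v$ which in addition satisfy $Dv=0$. We put $F=(DW,W')$.

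If $W$ is a static solution, then so is $W'$. We shall use two examples:

- $W=e^{k\tau}w$, where $k\ne0$ and $(H-k^2)w=0$ in $O$;
- $W=e^{-(1-\tau)L}h$ in $\mathbb R^d\times(-1,1)$, where $h\in L^2$.

The additional condition in case (M) follows from $k^2\langle w,v\rangle=a(w,v)=0$ in the first example, and from $Lv=0$ in the second.

The next lemma is our form of the ellipticity criterion of [11].

**Lemma 3.3.** *There is $\varepsilon_0>0$, depending only on the medium, with the following property. Let $W$ be a static solution in $O\times I$. Let $\phi\in C_c^\infty(O\times I;[0,1])$ and $0<t_0\le4$ satisfy*
$$t_0\,|X|\,|\nabla\phi(X)|\le\varepsilon_0\quad\text{for all }X.$$
*Then $t\mapsto F(e^t\,\cdot)\in L^2(\{\phi=1\})$ extends holomorphically from $(-t_0,t_0)$ to the disc $|t|<t_0$. Its norm there is at most $C\|F\|_{L^2(S)}$, where $S=\operatorname{supp}\phi$. Here all sets are intersected with $\Omega\times\mathbb R$.*

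*Proof. Step 1. The weak formulation in $\mathbb R^n$.* In case (G) let $\tilde D$ be the gradient in $X$, and let $p=1$. In case (M) let $p=2$, and let $\tilde D$ be the exterior derivative on one-forms $v\cdot dx+v_0\,d\tau$. Its components are $(\operatorname{curl}v,\ v'-\nabla v_0)$, and we regard $W$ as a one-form with $W_0=0$. In both cases $F=\tilde DW$ is a $p$-form.

Define $\tilde{\mathcal V}$ like $\mathcal V$, using $\Omega\times\mathbb R$, $\Sigma\times\mathbb R$ and $\tilde D$. It contains $C_c^\infty(\mathbb R;\mathcal V)$, by approximation with tensor products. Let $\tilde{\mathcal V}_S$ be the subspace of fields which vanish outside $S$, and let $\tilde{\mathbf A}=\operatorname{diag}(\mathbf A,\rho)$. We claim that
$$\int\tilde{\mathbf A}F\cdot\overline{\tilde Dv}=0,\qquad \int\tilde{\mathbf A}\tilde Dv\cdot\overline{\tilde Dv}\ge c\|\tilde Dv\|^2\qquad(v\in\tilde{\mathcal V}_S).\tag{3.3}$$
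By a cut-off and a mollification in $\tau$, it suffices to consider fields which have compact support in $O\times I$, vanish near $\Sigma\times\mathbb R$, and are smooth in $\tau$. For these, the inequality follows from (2.1) on each slice, and the identity from an integration by parts in $\tau$. In case (M) the term with $v_0$ drops out, because $\nabla v_0(\cdot,\tau)$ is a curl-free element of $\mathcal V$.

*Step 2. Real $t$.* Let $\varepsilon_0\le1/2$ and $\Phi_t(X)=e^{t\phi(X)}X$. The Jacobian is
$$\mathbf J_t=e^{t\phi}\,\mathbf P_t,\qquad \mathbf P_t=\operatorname{Id}+tX\nabla\phi^\top,\qquad|\mathbf P_t-\operatorname{Id}|\le\varepsilon_0 .$$
The map $\Phi_t$ is increasing on each ray from the origin and is the identity outside $S$. Hence it is a diffeomorphism which preserves $S$, $\Omega\times\mathbb R$, $\Sigma\times\mathbb R$ and $\tilde{\mathbf A}$. The pull-back $\Phi_t^*$ is therefore an automorphism of $\tilde{\mathcal V}_S$, and $\Phi_t^*W-W\in\tilde{\mathcal V}_S$.

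Let $M(\mathbf J)$ be the matrix by which $\mathbf J$ pulls back $p$-forms. It is a homogeneous polynomial of degree $p$ in $\mathbf J$, and
$$F_t:=\tilde D\Phi_t^*W=M(\mathbf J_t)\,F\circ\Phi_t .$$
A change of variables in (3.3) gives, for all $v\in\tilde{\mathcal V}_S$,
$$\int e^{(n-2p)t\phi}\,\tilde{\mathbf A}_tF_t\cdot\overline{\tilde Dv}=0,\qquad \tilde{\mathbf A}_t=\det\mathbf P_t\;M(\mathbf P_t)^{-\top}\tilde{\mathbf A}\,M(\mathbf P_t)^{-1}.$$
In case (M) the scalar factor is absent, since $n=2p$. In case (G) we remove it by replacing $v$ with $e^{-(n-2)t\phi}v$. In both cases $b_t(F_t,v)=0$, where
$$b_t(Y,v)=\int\tilde{\mathbf A}_tY\cdot\Big(\overline{\tilde Dv}-(n-2p)\,t\,\overline v\otimes\nabla\phi\Big),$$
and the last term occurs only in case (G).

*Step 3. Complex $t$.* The form $b_t$ is holomorphic for $|t|<t_0$, and $|\tilde{\mathbf A}_t-\tilde{\mathbf A}|\le C\varepsilon_0$. In case (G), Hardy's inequality on each ray gives $(n-2)\|v/|X|\|\le2\|\tilde Dv\|$. Since $|t\nabla\phi|\le\varepsilon_0/|X|$, we obtain
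$$|b_t(Y,v)-b_0(Y,v)|\le C\varepsilon_0\|Y\|_{L^2(S)}\|\tilde Dv\|.$$

Let $\mathcal Z$ be the closure of $\tilde D\tilde{\mathcal V}_S$ in $L^2(S)$. As a function of $Y$ and $\tilde Dv$, the form $b_t$ extends boundedly to $L^2(S)\times\mathcal Z$. By (3.3) it is uniformly coercive on $\mathcal Z$ if $\varepsilon_0$ is small. The Lax–Milgram lemma gives a unique $Y_t\in\mathcal Z$ with $b_t(F+Y_t,\cdot)=0$. It is holomorphic in $t$ and bounded by $C\|F\|_{L^2(S)}$.

For real $t$, Step 2 and uniqueness give $F+Y_t=F_t$. On $\{\phi=1\}$ we have $F_t=e^{pt}F(e^t\,\cdot)$. Thus $e^{-pt}(F+Y_t)$ is the required extension. ∎

### 3.2. Solutions can be scaled by large angles

Fix $\mu=4e^{5/\varepsilon_0}$. Let $\mathbb D_r=\{|\zeta|<r\}\setminus(-r,0]$ be the slit disc. We denote holomorphic extensions by the same symbols as the original functions.

**Proposition 3.4.** *Let $W$ be a static solution in $B_R\times(-R,R)$. Then $\zeta\mapsto U_\zeta F(0)|_{B_1}\in L^2$ extends holomorphically from $(0,R/\mu)$ to $\mathbb D_{R/\mu}$. With $r=|\zeta|$,*
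$$\|U_\zeta F(0)\|_{B_1}\le C\sup_{|\tau|\le\mu r/2}\Big(\|F(\tau)\|_{B_{\mu r/2}}+r\|F'(\tau)\|_{B_{\mu r/2}}\Big).$$

*Proof.* Fix $0<r<R/\mu$. Since $\log(\mu/4)=5/\varepsilon_0$, there is a smooth radial function $0\le\phi\le1$ with
$$\phi=1\ \text{ for }|X|\le2r,\qquad\phi=0\ \text{ for }|X|\ge\mu r/2,\qquad 4|X||\nabla\phi|\le\varepsilon_0 .$$
Apply Lemma 3.3 with $t_0=4$, and put $\zeta=re^t$. The function $F(\zeta x,\zeta\tau)\in L^2(B_1\times(0,1))$ extends holomorphically to $|\log\zeta-\log r|<4$. Its norm is at most
$$Cr^{-n/2}\|F\|_{L^2(|X|\le\mu r/2)}\le Cr^{-d/2}\sup_{|\tau|\le\mu r/2}\|F(\tau)\|_{B_{\mu r/2}}.$$
The same holds for $F'$. For real $\zeta$ we have
$$F(\zeta x,0)=\int_0^1\big(F(\zeta x,\zeta\tau)-(1-\tau)\,\zeta F'(\zeta x,\zeta\tau)\big)\,d\tau .$$
This gives the extension and the bound in the disc $|\log\zeta-\log r|<4$. Two such discs intersect, if at all, in a convex set containing a real interval. So the extensions for different $r$ agree. They cover $\mathbb D_{R/\mu}$ because $4>\pi$. ∎

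We apply this to our two examples of static solutions.

**Corollary 3.5.** *Let $k\in\mathbb C\setminus\{0\}$, and let $w$ solve $(H-k^2)w=0$ in $B_R$. Then $\zeta\mapsto U_\zeta w|_{B_1}\in\mathcal X(B_1)$ extends holomorphically to $\mathbb D_{R/\mu}$, and*
$$\|U_\zeta w\|_{1,B_1}\le C\big(1+|k\zeta|^{-1}\big)e^{C|k\zeta|}\,\|w\|_{B_{\mu|\zeta|}}.$$

*Proof.* For $W=e^{k\tau}w$ we have $F(0)=(Dw,kw)$. By Lemma A.1, the bound of Proposition 3.4 is at most $Cr^{-1}e^{C|k|r}\|w\|_{B_{\mu r}}$. The pair $(U_\zeta w,\zeta U_\zeta Dw)$ lies in the graph of $D$ for real $\zeta$. This graph is a closed subspace, so the pair lies in it for all $\zeta$. ∎

Let $\chi_r$ denote multiplication by the indicator function of $B_r$.

**Corollary 3.6.** *The operator $K_r(\tau)=\chi_rHe^{-\tau L}\chi_r$ on $L^2$, defined for $\operatorname{Re}\tau>0$, continues holomorphically to $\{|\tau|>2\mu r,\ |\arg\tau|<\pi\}$. There it satisfies $\|K_r(\tau)\|\le C|\tau|^{-2}$.*

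*Proof.* Let $W=e^{-(1-\tau)L}h$. By (2.1) and the spectral theorem, $\|F(\tau)\|+\|F'(\tau)\|\le C\|h\|$ for $|\tau|\le1/2$. The second component of $F(0)$ is $Le^{-L}h$. By Proposition 3.4, the operator
$$T(\zeta)=\chi_1U_\zeta Le^{-L}$$
extends to a bounded holomorphic function on $\mathbb D_{1/\mu}$.

For real $\zeta$, (2.1) gives $T(\zeta)T(\zeta)^*=\zeta^{-2}K_1(2/\zeta)$. Hence $4\tau^{-2}T(2/\tau)T(2/\bar\tau)^*$ is the required continuation of $K_1$. The general case follows from $K_r(\tau)=r^{-2}U_r^{-1}K_1(\tau/r)U_r$. ∎

### 3.3. The resolvent has limits on the real axis

**Proposition 3.7.** *Let $r\ge1$.*

1. *The operator $G(k):\mathcal X'(B_r)\to\mathcal X(B_r)$ extends norm-continuously to $\{\operatorname{Im}k\ge0,\ k\ne0\}$.*
2. *If $h\in L^2$ is supported in $B_r$, then $\|G(\pm\omega)h\|_{1,B_r}\le C_\omega r\|h\|$.*
3. *For fixed $\omega$ and fixed $h\in L^2$ with bounded support, $\|G(\pm\omega)h\|_{B_r}=O(r^{1/2})$ as $r\to\infty$.*

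*Proof. Step 1. Continuation in $L^2$.* We have
$$G(k)=\frac1{2k}\big((L-k)^{-1}-(L+k)^{-1}\big).$$
Near the positive axis the second term is holomorphic, with $\|(L+k)^{-1}\|\le1/\operatorname{Re}k$.

For the first term put $\tau_1=1+3i\mu r$ and
$$m_k(\lambda)=\frac{1-(\lambda/k)^2e^{-\tau_1(\lambda-k)}}{\lambda-k},\qquad\lambda\ge0 .$$
The singularity at $\lambda=k$ is removable, and $m_k(L)$ is a bounded operator which is holomorphic in $k\neq0$. For $0<\arg k<\pi/4$ the spectral theorem gives
$$\chi_r(L-k)^{-1}\chi_r=\chi_rm_k(L)\chi_r+k^{-2}\int_\ell e^{\tau k}K_r(\tau)\,d\tau,\tag{3.4}$$
where $\ell=\tau_1+i[0,\infty)$. By Corollary 3.6 we may turn this ray into $\ell=\tau_1+e^{3\pi i/4}[0,\infty)$. The right-hand side is then holomorphic for $|\arg k|<\pi/4$. Taking adjoints in (3.4) gives the corresponding formula for $\operatorname{Im}k<0$, which treats $G$ near the negative axis.

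*Step 2. Continuity in the stronger norms.* For any source $f$, the difference $w=(G(k)-G(k'))f$ solves
$$Hw=k^2G(k)f-k'^2G(k')f .$$
By Lemma A.1, continuity up to the real axis in the norms $\|\cdot\|_{B_r}$, for all $r$, implies the same in the norms $\|\cdot\|_{1,B_r}$. By Step 1 this applies to sources in $L^2$. Taking adjoints, we obtain continuity from $\mathcal X'(B_r)$ to $L^2$ on bounded sets. Applying the same argument once more proves statement 1.

*Step 3. The bounds.* At $k=\omega$ the integral in (3.4) is bounded by $C_\omega$, uniformly in $r$. The numerator of $m_\omega$ vanishes at $\omega$, is bounded by $C_\omega$, and has derivative bounded by $C_\omega r$. Thus
$$|m_\omega(\lambda)|\le C_\omega\min\big(r,|\lambda-\omega|^{-1}\big).$$
This gives $\|\chi_rG(\pm\omega)\chi_r\|\le C_\omega r$. Using this bound for $r+1$, together with Lemma A.1, proves statement 2.

Let $\nu$ be the spectral measure of $h$ for $L$. By Step 1 and Stone's formula, it has a continuous density on $(0,\infty)$. Therefore $\int|m_\omega|^2d\nu=O(r)$. Formula (3.4) and its adjoint now give statement 3. ∎

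By continuity, $G(\pm\omega)f$ solves $(H-\omega^2)u=f$. The last identity in (2.1) and the relation $G(k)^*=G(-\bar k)$ also remain valid for real $k\ne0$.

### 3.4. The limits decay along complex rays

The following result replaces the explicit analysis of the scaled fundamental solution in [11]. Dilating the observation point is equivalent to contracting the source and changing the frequency, and contractions are controlled by Corollary 3.5.

**Proposition 3.8.** *Let $f\in\mathcal X'(B_1)$ and $u^\pm=G(\pm\omega)f$. Then $u^\pm[z]$ extends continuously to $\{\operatorname{Re}z>2\mu,\ \pm\operatorname{Im}z\ge0\}$. The extension is holomorphic in the interior and satisfies*
$$\|u^\pm[z]\|_{1,Q}\le C_\omega\,|z|\,\frac{e^{-c\omega|\operatorname{Im}z|}}{|\operatorname{Im}z|}\,\|f\|_{-1}.\tag{3.5}$$

*Proof.* Let $\operatorname{Im}k\ge0$, $k\neq0$, and $g\in\mathcal X'(Q)$. The field $G(k)g$ solves the homogeneous equation in $B_1$. By Corollary 3.5, the operator
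$$\mathcal T(k,\zeta):\mathcal X'(Q)\to\mathcal X(B_1),\qquad g\mapsto U_\zeta G(k)g|_{B_1},$$
is holomorphic in $\zeta\in\mathbb D_{1/\mu}$. By Proposition 3.7 it is locally bounded in $(k,\zeta)$, and for real $\zeta$ it is continuous in $k$. Vitali's theorem then shows that it is jointly continuous.

The integral of $\mathcal T(\cdot,\zeta)$ over a closed contour in $\{\operatorname{Im}k>0\}$ vanishes for real $\zeta$, and hence for all $\zeta$. So $\mathcal T$ is jointly holomorphic for $\operatorname{Im}k>0$.

For real $z>2\mu$, (2.1) gives
$$\langle U_zu^\pm,g\rangle=\langle f,G(\mp\omega)U_{1/z}\,g\rangle=z^2\langle f,U_{1/z}G(\mp\omega z)g\rangle .$$
The required extension is therefore
$$u^\pm[z]=z^{2-d/2}\,\mathcal T(\mp\omega\bar z,\,1/\bar z)^*f .$$
Here $|k\zeta|=\omega$, $\mu|\zeta|<1/2$, and $\operatorname{Im}k=\omega|\operatorname{Im}z|$. Corollary 3.5 gives $\|\mathcal T(k,\zeta)g\|_{1,B_1}\le C_\omega\|G(k)g\|_{B_{1/2}}$, and Lemma A.2 yields (3.5). ∎

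By rescaling, the same conclusion holds for every source, with different constants.

### 3.5. Proof of Theorem 3.2

We first record Green's formula. For a smooth real function $\psi$, the commutator $[D,\psi]$ is a multiplication operator of size at most $|\nabla\psi|$. Put
$$q_\psi(v,w)=\int_\Omega\Big(\mathbf A[D,\psi]v\cdot\overline{Dw}-\mathbf ADv\cdot\overline{[D,\psi]w}\Big).$$
This equals $a(\psi v,w)-a(v,\psi w)$ whenever these two integrals converge.

Fix a smooth $\eta$ with $\eta=1$ on $B_{5/4}$ and $\eta=0$ outside $B_{7/4}$, and let $\eta_r=\eta(\cdot/r)$. Then $q_\eta$ is a bounded form on $\mathcal X(Q)$. Suppose that $v$ and $w$ solve the equation in $\mathbb R^d$ at frequency $\omega$, with sources $f$ and $h$. Testing the two equations with $\eta_rw$ and $\eta_rv$ gives, for large $r$,
$$\langle v,h\rangle-\langle f,w\rangle=q_{\eta_r}(v,w)=r^{d-2}q_\eta(v[r],w[r]).\tag{3.6}$$

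*Step 1. Proof of statement 1.* By Propositions 3.7 and 3.8, the limits exist and $G(\omega)f$ is outgoing. Let $v$ be any outgoing solution. Take $h\in L^2$ with bounded support, and let $w=G(-\omega)h$. The function
$$z\mapsto z^{d-2}q_\eta(v[z],w[\bar z])$$
is holomorphic in a quadrant and continuous up to the real axis. There it is constant by (3.6), so it is constant everywhere. By (3.5) it tends to zero along vertical lines. Hence $\langle v,h\rangle=\langle f,w\rangle=\langle G(\omega)f,h\rangle$, and so $v=G(\omega)f$.

*Step 2. The difference of the two limits.* The form
$$(f,h)\mapsto\tfrac1{2i}\big\langle(G(\omega)-G(-\omega))f,h\big\rangle$$
is Hermitian and nonnegative, being a limit of the forms of $\operatorname{Im}G(k)$ with $\operatorname{Im}k^2>0$. Its value at $(f,f)$ is $E(f)$. For $w=u^+-u^-$, the Cauchy–Schwarz inequality and Proposition 3.7(2) give
$$\|w\|_{B_r}^2\le C_\omega\, r\,E(f),\qquad r\ge1 .$$
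The field $w$ solves the homogeneous equation in all of $\mathbb R^d$. By Corollary 3.5 with $\zeta=2z$, the map $w[z]$ is holomorphic for $\operatorname{Re}z>1$, and
$$\|w[z]\|_{1,Q}\le C_\omega e^{C\omega|z|}E(f)^{1/2}.$$

*Step 3. Continuation to a half-plane.* Define $u[z]=u^+[z]$ for $\operatorname{Im}z\ge0$, and $u[z]=u^-[z]+w[z]$ for $\operatorname{Im}z\le0$. The two definitions agree on the real axis. By Morera's theorem, $u[z]$ is holomorphic for $\operatorname{Re}z>2\mu$.

The function $\|u[z]\|_{1,Q}^{1/2}$ is subharmonic, and $|\operatorname{Im}z|^{-1/2}$ has bounded averages over unit discs. Averaging therefore removes the denominator in (3.5). For $\operatorname{Re}z\ge z_1:=2\mu+2$ we obtain
$$\|u[z]\|_{1,Q}\le C_\omega\Big(|z|e^{-c\omega|\operatorname{Im}z|}\|f\|_{-1}+e^{C\omega|z|}E(f)^{1/2}\Big).$$

*Step 4. A quantitative form of Carlson's theorem.* Write $z=z_1+\xi$, with $\xi$ in the half-disc $\{\operatorname{Re}\xi\ge0,\ |\xi|\le N\}$. After increasing $C$, Step 3 gives
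$$\|z^{-1}u[z]\|_{1,Q}\le\Lambda e^{-c\omega|\operatorname{Im}\xi|},\qquad\Lambda=C_\omega\big(\|f\|_{-1}+e^{C\omega N}E(f)^{1/2}\big).$$
The function
$$\beta(\xi)=\frac2\pi\operatorname{Re}\Big(\xi\log\frac N\xi\Big)=\frac2\pi\Big(\operatorname{Re}\xi\,\log\frac N{|\xi|}+\operatorname{Im}\xi\,\arg\xi\Big)$$
is harmonic in the half-disc and continuous up to its boundary, where $\beta\le|\operatorname{Im}\xi|$. By the maximum principle,
$$\log\|z^{-1}u[z]\|_{1,Q}+c\omega\beta(\xi)\le\log\Lambda$$
throughout the half-disc. For real $\xi\in[1,N]$ this is (3.2). If $E(f)=0$, letting $N\to\infty$ gives $u[z_1+\xi]=0$ for all $\xi\ge1$. ∎

### 3.6. Proof of Theorem 3.1

After rescaling we may assume $R<1/2$. Fix a smooth real $\psi$ with $\psi=0$ on $B_{1/2}$ and $\psi=1$ outside $B_{3/4}$. Then $v=\psi u$ solves
$$(H-\omega^2)v=f\ \text{ in }\mathbb R^d,\qquad f=q_\psi(u,\cdot)\in\mathcal X'(B_1).$$

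*Step 1. The solution vanishes far away.* Let $h\in L^2$ have bounded support, and let $w=G(\pm\omega)h$. By Lemma A.1, for large $r$,
$$|q_{\eta_r}(v,w)|\le C_\omega r^{-1}\|u\|_{rQ}\|w\|_{rQ}.$$
By (3.1) and Proposition 3.7(3), this tends to zero along a sequence $r\to\infty$. Hence (3.6) gives $\langle v,h\rangle=\langle f,G(\pm\omega)h\rangle$, that is,
$$v=G(\omega)f=G(-\omega)f .$$
Thus $E(f)=0$. By Theorem 3.2, $u$ vanishes for large $|x|$.

*Step 2. The solution is analytic in the radius.* Let $\mathcal A=\{r_1<|x|<r_2\}$ with $r_1>R$. Apply Lemma 3.3 to $W=e^{\omega\tau}u$ in $\{|x|>R\}\times\mathbb R$, with $\phi=1$ on $\mathcal A\times(0,1)$ and $t_0$ small. Since
$$u(e^tx)=\frac1\omega\int_0^1e^{-\omega e^t\tau}\,W'(e^tx,e^t\tau)\,d\tau,$$
the map $t\mapsto u(e^t\,\cdot)\in L^2(\Omega\cap\mathcal A)$ is analytic near $t=0$. Replacing $\mathcal A$ by $e^{t_1}\mathcal A$ shows that it is analytic near every $t_1\ge0$. It vanishes for large $t$ by Step 1, hence also for $t=0$. As $\mathcal A$ is arbitrary, $u=0$ for $|x|>R$. ∎

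## 4. Scattering by local perturbations

We now consider a medium which agrees with a conical one for $|x|>R$. Inside $B_R$ the geometry and the coefficients are arbitrary, subject to Assumption 2.1. We write $H_1,\mathcal V_1,G_1(k)$ for the perturbed medium, and keep $H,G(k)$ for the conical one.

### 4.1. The scattering problem is well-posed

**Assumption 4.1.** Every sequence in $\mathcal V_1\cap(\ker H_1)^\perp$ which is bounded in each norm $\|\cdot\|_{1,B_r}$ has a subsequence which converges in each norm $\|\cdot\|_{B_r}$.

For Lipschitz geometries this is the compact embedding of $H^1$ in case (G). In case (M), with a perfectly conducting boundary, it is the compactness theorem of [26].

We call a medium *piecewise homogeneous* if the following two conditions hold.

- Up to a null set, $\Omega$ is the disjoint union of finitely many connected open cells on which $\mathbf A$ and $\rho$ are constant.
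- Any two cells are joined by a chain of neighbours. Two cells are neighbours if some ball in $\Omega$ meets both and is covered by them up to a null set.

**Theorem 4.2.**

1. *Every eigenfunction of $H_1$ with a positive eigenvalue vanishes for $|x|>R$. If the medium is piecewise homogeneous, then $H_1$ has no positive eigenvalues.*
2. *Let Assumption 4.1 hold, and suppose that $\omega^2$ is not an eigenvalue. For every $f_0\in L^2$ with bounded support, the equation $(H_1-\omega^2)u=f_0$ has exactly one outgoing solution. It is the limit of $G_1(k)f_0$ as $k\to\omega$, in each norm $\|\cdot\|_{1,B_r}$.*
3. *If Assumption 4.1 holds and the medium is piecewise homogeneous, then the spectrum of $H_1$ in $(0,\infty)$ is purely absolutely continuous.*

*Proof. Step 1. Eigenfunctions.* The first assertion follows from Theorem 3.1. Now let the medium be piecewise homogeneous. In each cell an eigenfunction $u$ solves an elliptic system with constant coefficients; in case (M) we adjoin the equation $\operatorname{div}\rho u=0$. So $u$ is analytic in each cell, and it vanishes in the cells which meet $\{|x|>R\}$.

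Suppose that $u$ vanishes in one cell. In a ball shared with a neighbour, it then solves the constant-coefficient system of that neighbour. It is therefore analytic in the ball, and it vanishes in the neighbour as well. Hence $u=0$.

*Step 2. Uniqueness.* After enlarging $R$ and rescaling, we may assume $R<1/2$ and $\operatorname{supp}f_0\subset B_R$. Let $\psi$ be as in Section 3.6. Let $u$ be either $G_1(k)f_0$, or an outgoing solution with $k=\omega$. In both cases
$$\psi u=G(k)f,\qquad f=q_\psi(u,\cdot),\qquad\|f\|_{-1}\le C(1+|k|)\big(\|u\|_{B_1}+\|f_0\|\big).\tag{4.1}$$
For $k=\omega$ the first identity is Theorem 3.2(1). The bound follows from Lemma A.1.

For $k=\omega$ we apply Green's formula in each of the two media. Since $q_{\eta_r}(u,u)=q_{\eta_r}(\psi u,\psi u)$ for large $r$, we find
$$E(f)=\operatorname{Im}\langle u,f_0\rangle.\tag{4.2}$$
If $f_0=0$, Theorem 3.2(2) shows that $u$ has bounded support. As $\omega^2$ is not an eigenvalue, $u=0$.

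*Step 3. Existence.* We claim that $\|G_1(k)f_0\|_{B_1}/\|f_0\|$ is bounded for $k$ near $\omega$. Otherwise there are $k_j\to\omega$ and $f_j\to0$, supported in $B_R$, such that $u_j=G_1(k_j)f_j$ has $\|u_j\|_{B_1}=1$.

By (4.1), Proposition 3.7 and Lemma A.1, the sequence $u_j$ is bounded in each norm $\|\cdot\|_{1,B_r}$. If $\Pi$ is the orthogonal projection onto $\ker H_1$, then $\Pi u_j=-k_j^{-2}\Pi f_j$ converges in $\mathcal V_1$. By Assumption 4.1 and Lemma A.1, a subsequence of $u_j$ converges in each norm $\|\cdot\|_{1,B_r}$. The limit solves the homogeneous equation and has norm one on $B_1$. It satisfies (4.1) with $k=\omega$, so it is outgoing. This contradicts Step 2.

For fixed $f_0$, the same compactness argument now shows that every sequence $G_1(k_j)f_0$ with $k_j\to\omega$ has a subsequence converging to an outgoing solution. Together with uniqueness this proves statement 2.

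Under the hypotheses of statement 3, the function $\langle G_1(k)f_0,f_0\rangle$ is thus bounded near every $\omega>0$, for a dense set of $f_0$. Stone's formula gives absolute continuity. ∎

### 4.2. An exponential bound at high frequencies

**Theorem 4.3.** *In case (G), let $\mathbf A$ and $\rho$ be constant. Let $\Omega$ be a connected domain with real analytic boundary which agrees outside a ball with $\mathbb R^d$ or with a half-space. Let $\Sigma$ be a union of components of $\partial\Omega$. Then for every $r$ there is $C_r$ such that the outgoing solution satisfies*
$$\|u\|_{B_r}\le e^{C_r\omega}\|f_0\|$$
*for all $\omega\ge1$ and all $f_0\in L^2$ supported in $B_r$.*

We use two classical facts. Let $W$ solve a homogeneous coercive elliptic system with constant coefficients, with Dirichlet or natural conditions on an analytic boundary, in a neighbourhood $\mathcal O$ of a compact connected subset $K$ of the closed domain.

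First, $W$ extends holomorphically to a complex neighbourhood of $K$ which does not depend on $W$, and it is bounded there by $C\|W\|_{L^2(\mathcal O)}$ [16, Section 6.6]. Second, propagation of smallness for analytic functions [24] then gives, for every nonempty open $\mathcal O'\subset K$,
$$\sup_K|W|\le C\|W\|_{L^2(\mathcal O')}^{\theta}\|W\|_{L^2(\mathcal O)}^{1-\theta}.\tag{4.3}$$
Here $C$ and $\theta\in(0,1)$ depend on the sets but not on $W$.

*Proof of Theorem 4.3.* Theorem 4.2 applies at every frequency. After a translation and a rescaling, the perturbation and $B_r$ lie in $B_R$ with $R<1/2$. Put $\mathcal N=\|u\|_{B_1}+\|f_0\|$ and $z_2=z_1+1$. By (4.1) and the adjoint of Proposition 3.7(2), we have $\|u\|_{B_{3z_2}}\le e^{C\omega}\mathcal N$.

*Step 1. The interior estimate.* By the Lax–Milgram lemma, the problem
$$H_1W_1-W_1''=e^{\omega\tau}f_0\ \text{ for }|\tau|<3,\qquad W_1(\pm3)=0,$$
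has a solution with $\|W_1\|_{L^2}\le Ce^{3\omega}\|f_0\|$. Then $W=e^{\omega\tau}u-W_1$ solves the homogeneous system. We apply (4.3) with
$$K=(\overline\Omega\cap\overline B_{2z_2})\times[-1,1],\qquad\mathcal O'=(\Omega\cap z_2Q)\times(-1,1),\qquad\mathcal O=B_{3z_2}\times(-2,2).$$
Since $\|f_0\|\le\mathcal N$, this gives $\mathcal N\le e^{C\omega}(\|u\|_{z_2Q}+\|f_0\|)^\theta\mathcal N^{1-\theta}$. Hence, with a larger $C$,
$$\mathcal N\le e^{C\omega}\big(\|u\|_{z_2Q}+\|f_0\|\big).$$

*Step 2. The exterior estimate.* By (3.2) with $\xi=1$, together with (4.1) and (4.2),
$$\|u\|_{z_2Q}\le e^{C\omega}N^{-c\omega}\Big(\mathcal N+e^{C\omega N}\big(\mathcal N\|f_0\|\big)^{1/2}\Big).$$
The constants do not depend on $N$ or $\omega$. Fix $N$ so large that $e^{2C}N^{-c}\le1/2$, and insert this estimate into Step 1. The first term is absorbed, which leaves $\mathcal N\le e^{C'\omega}(\mathcal N\|f_0\|)^{1/2}$. Thus $\mathcal N\le e^{2C'\omega}\|f_0\|$. ∎

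## Used notation

| symbol | description | definition |
|---|---|---|
| $D,\ \mathbf A,\ \rho$ | gradient or curl, material coefficients | Section 2.1.1 |
| $\mathcal V,\ \mathcal X(S),\ \mathcal X'(S)$ | energy space, local energy space, sources | Section 2.1.1 |
| $H,\ L,\ G(k)$ | spatial operator, its square root, resolvent | Section 2.1.1 |
| $U_\zeta,\ Q,\ u[z]$ | dilation, unit shell, dilated field on $Q$ | Section 2.1.2 |
| $W,\ F$ | static solution and $(DW,W')$ | Section 3.1 |
| $\mu,\ \mathbb D_r$ | separation constant, slit disc | Section 3.2 |
| $E(f)$ | radiated power | Theorem 3.2 |
| $q_\psi$ | commutator form | Section 3.5 |

## Appendix A. Auxiliary energy estimates

The first estimate is Caccioppoli's inequality.

**Lemma A.1.** *Let $u$ solve $(H-k^2)u=h$ in the $\delta$-neighbourhood $S_\delta$ of a bounded set $S$, with $h\in L^2(\Omega\cap S_\delta)$. Assume that $\delta\le1$ or that the medium is conical. Then*
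$$\|Du\|_S\le C\big((|k|+\delta^{-1})\|u\|_{S_\delta}+\delta\|h\|_{S_\delta}\big).$$

*Proof.* Choose $\psi\in C_c^\infty(S_\delta;[0,1])$ with $\psi=1$ near $S$ and $|\nabla\psi|\le C/\delta$. We have the identity
$$a(\psi u,\psi u)=\operatorname{Re}a(u,\psi^2u)+\int_\Omega\mathbf A[D,\psi]u\cdot\overline{[D,\psi]u}.$$
By the equation, $a(u,\psi^2u)=\langle k^2u+h,\psi^2u\rangle$. The claim follows from Assumption 2.1 if $\delta\le1$, and from (2.1) if the medium is conical. ∎

The second is an estimate of Combes–Thomas type.

**Lemma A.2.** *In a conical medium, for $\operatorname{Im}k>0$ and $g\in\mathcal X'(Q)$,*
$$\|G(k)g\|_{B_{1/2}}\le C\big(1+|k|^{-1}\big)\frac{e^{-c\operatorname{Im}k}}{\operatorname{Im}k}\,\|g\|_{-1}.$$

*Proof.* Let $s=-ik$, so that $\operatorname{Re}s=\operatorname{Im}k$. For $0<\kappa\le1$ put
$$\psi=\kappa\operatorname{Re}s\,(1-|x|)_+,\qquad v=e^\psi G(k)g,\qquad\mathcal E^2=\|Dv\|^2+|s|^2\|v\|^2 .$$
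We test the equation with $se^\psi v$ and take real parts. Since $\psi=0$ on $Q$,
$$\operatorname{Re}\big(\bar s\,a(e^{-\psi}v,e^\psi v)\big)+|s|^2\operatorname{Re}s\,\langle v,v\rangle\le|s|\,\|g\|_{-1}\|v\|_1\le(1+|s|)\|g\|_{-1}\mathcal E .$$
From $|\nabla\psi|\le\kappa\operatorname{Re}s\le|s|$ we get
$$|s|\,\big|a(e^{-\psi}v,e^\psi v)-a(v,v)\big|\le C\kappa\operatorname{Re}s\ \mathcal E^2 .$$
For small $\kappa$, (2.1) therefore yields $\operatorname{Re}s\ \mathcal E\le C(1+|s|)\|g\|_{-1}$. The claim follows because $|s|\|v\|\le\mathcal E$ and $\psi\ge\kappa\operatorname{Re}s/2$ on $B_{1/2}$. ∎
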